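# The embedding problem for right-angled Artin groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite graph $\Gamma$ such that no algorithm decides, given a finite graph $\Delta$, whether the right-angled Artin group $A(\Delta)$ embeds in $A(\Gamma)$. The problem is $\Sigma^0_2$-complete, even for connected triangle-free $\Delta$. This answers a question of Crisp–Sageev–Sapir and Kim–Koberda.

## 1. Introduction

The right-angled Artin group $A(\Gamma)$ of a simple graph $\Gamma$ is generated by the vertices, subject to the relations that adjacent vertices commute. Its dimension is the largest size of a clique in $\Gamma$. Crisp, Sageev and Sapir [CSS, §1] and Kim and Koberda [KK, §1] posed the *embedding problem*: is there an algorithm that decides, given finite graphs $\Delta$ and $\Gamma$, whether $A(\Delta)$ embeds in $A(\Gamma)$?

**Previous results.** Kim and Koberda [KK] proved that if $\Gamma$ is triangle-free or $\Delta$ is a forest, then $A(\Delta)$ embeds in $A(\Gamma)$ exactly when $\Delta$ is an induced subgraph of the extension graph of $\Gamma$. Casals-Ruiz, Duncan and Kazachkov [CDK] extended this criterion to triangle-built $\Gamma$ and showed that it fails in general. Casals-Ruiz [C1] proved that the criterion is decidable. In particular, the embedding problem is decidable for targets of dimension at most two; see also [G]. For $\Gamma$ without induced squares, Abgrall, Gurieva and Horbez [AGH] decide whether $A(\Delta)$ embeds in some graph product of free abelian groups over $\Gamma$. They record the embedding problem itself as open.

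On the negative side, subgroup membership is undecidable in $F_2\times F_2$ (Mihailova [M]) and in every incoherent right-angled Artin group (Kazachkov [Ka]). Using [Ka], Yang and Zhang [YZ] showed that one cannot decide whether a given tuple in a right-angled Artin group is a free basis of the subgroup it generates. These results concern a given subgroup or homomorphism, whereas the embedding problem quantifies over all homomorphisms. For partially commutative *monoids*, Kunc [Ku] proved that the existence of an embedding is undecidable.

**New results.** Let $W_0,W_1,\dots$ be a standard enumeration of the computably enumerable subsets of $\mathbb N$.

**Theorem A.** *There are a finite graph $\Gamma$ with $\dim A(\Gamma)\le 9$ and a computable sequence of finite connected triangle-free graphs $\Delta_n$ such that*
$$A(\Delta_n)\text{ embeds in }A(\Gamma)\iff W_n\text{ is finite}.$$

**Corollary B.** *Let $\Gamma$ be this graph.*

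1. *The set of finite graphs $\Delta$ such that $A(\Delta)$ embeds in $A(\Gamma)$ is $\Sigma^0_2$-complete. Thus it is undecidable, and neither it nor its complement is computably enumerable.*
2. *No computable function $f$ has the following property: whenever $A(\Delta)$ embeds in $A(\Gamma)$, some embedding sends all vertices to words of length at most $f(|\Delta|)$.*
3. *Deciding whether two right-angled Artin groups embed in each other is $\Sigma^0_2$-complete.*

**Method.** We start from an idea that Casals-Ruiz [C2] used for quasi-isometric classification. If a graph has no short cycles, leaves or separating stars, then every injective endomorphism of its group sends the generators to powers of themselves, up to one conjugation and a graph automorphism. Only the exponents are free, and they become invertible over $\mathbb Q$.

In §3 we prove a relative form of this rigidity, for a "frame" that can be attached to any graph. The frame lets us prescribe the supports of the images of further generators, but not their exponents. In §§4–6 we therefore build a linear machine over $\mathbb Q$ whose coefficients are these unknown exponents. It produces a relation for every choice of exponents exactly when $W_n$ is infinite.

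Other ingredients have precedents too. Maps sending letters to products of commuting letters are central in [Ku] and [KK]. Graphs of large girth and chromatic number are used as obstructions in [KK]. The machine uses Mihailova's fibre product [M]. The letter $t$ in §7 is a centralizer extension, as in [Ka].

## 2. Preliminaries

We identify a set of vertices with the subgraph it induces. An induced subgraph $X$ generates a retract $\langle X\rangle\cong A(X)$, and $\langle X\rangle\cap\langle Y\rangle=\langle X\cap Y\rangle$. We write $\operatorname{lk}(x)$ for the set of neighbours of $x$, and $\operatorname{st}(x)=\operatorname{lk}(x)\cup\{x\}$.

The *type* $\tau(g)$ of $g\ne1$ is the set of vertices occurring in a cyclically reduced conjugate of $g$. Servatius' centralizer theorem [Se] states that a cyclically reduced $g$ has centralizer
$$C(g)=\langle g_1\rangle\times\dots\times\langle g_k\rangle\times\Big\langle\bigcap_{x\in\tau(g)}\operatorname{lk}(x)\Big\rangle .$$
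Here the $g_i$ are the pure factors of $g$. They are not proper powers, their types are the components of the complement graph of $\tau(g)$, and $g$ is a product of nonzero powers of them. We use three immediate consequences, for $g,h\neq1$.

* **(C1)** For a vertex $x$ and $k\neq0$, we have $C(x^k)=\langle\operatorname{st}(x)\rangle$. Hence if $\tau(g)=\{x\}$ and $h$ commutes with $g$, then $\tau(h)\subseteq\operatorname{st}(x)$.
* **(C2)** If $C(g)$ is nonabelian, the vertices of $\tau(g)$ have at least two common neighbours.
* **(C3)** If $g$ and $h$ commute and have the same type, then $C(g)=C(h)$.

**Lemma 1.** *Let $\Gamma=X\sqcup Y$, and put $G_y=\langle\operatorname{lk}(y)\cap X\rangle$ for $y\in Y$. Let $\widetilde Y$ be the graph with vertices $(y,gG_y)$, and with an edge from $(y,gG_y)$ to $(y',gG_{y'})$ for every edge $yy'$ of $Y$ and every $g\in A(X)$. Then $(y,gG_y)\mapsto gyg^{-1}$ identifies $A(\widetilde Y)$ with the kernel of the retraction $A(\Gamma)\to A(X)$.*

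*Proof.* The group $A(X)$ acts on $\widetilde Y$ by left multiplication. The stated map and the identity of $A(X)$ define a homomorphism $A(\widetilde Y)\rtimes A(X)\to A(\Gamma)$. The assignments $x\mapsto x$ and $y\mapsto(y,G_y)$ respect the relations of $A(\Gamma)$ and define its inverse. ∎

**Lemma 2 (extension).** *Let $\Delta=B\sqcup Y$ and $\Gamma=X\sqcup Y$ induce the same graph on $Y$. Suppose every edge of $Y$ has an endpoint with no neighbour in $X$. Let $\phi:A(B)\to A(X)$ be injective, with*
$$\phi^{-1}\big(\langle\operatorname{lk}_\Gamma(y)\cap X\rangle\big)=\langle\operatorname{lk}_\Delta(y)\cap B\rangle\qquad\text{for all }y\in Y.$$
*Then $\phi$ and the identity on $Y$ define an embedding $A(\Delta)\to A(\Gamma)$.*

*Proof.* Write the hypothesis as $\phi^{-1}(G_y)=G'_y$. It shows that the homomorphism exists. On the kernels described in Lemma 1, the homomorphism is induced by the graph map $(y,gG'_y)\mapsto(y,\phi(g)G_y)$, which is injective.

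Suppose the images of $(y,gG'_y)$ and $(y',g'G'_{y'})$ are adjacent. Then $yy'$ is an edge, so we may assume $G_y=1$. Hence $\phi(g)\in\phi(g')G_{y'}$, so $g\in g'G'_{y'}$, and the original vertices are adjacent. Thus the graph map is an isomorphism onto an induced subgraph. The homomorphism is injective on the kernel and induces the injection $\phi$ on the quotient, so it is injective. ∎

**Lemma 3 (chains).** *Let $\Sigma\subseteq\Gamma$ be an independent set and let $s_0,\dots,s_{m-1}\in\Sigma$. Take copies of $\Gamma\setminus\Sigma$ numbered $0,\dots,m$, and write $x^{(i)}$ for the vertex $x$ in copy $i$. Form $\Gamma'$ by identifying $x^{(i)}$ with $x^{(i+1)}$ for all $x\in\operatorname{lk}(s_i)$, merging repeated edges. Then $A(\Gamma')$ embeds in $A(\Gamma)$.*

*Proof.* Apply Lemma 1 with $X=\Sigma$, so that $A(X)$ is free. Put $g_i=s_0\cdots s_{i-1}$ and send $x^{(i)}$ to $(x,g_iG_x)$. For $i\le j$, we have $g_iG_x=g_jG_x$ exactly when $s_i,\dots,s_{j-1}\in\operatorname{lk}(x)$. So the map is well defined and injective, and it preserves edges.

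If $g_iG_x$ meets $g_jG_y$, the reduced word $s_i\cdots s_{j-1}$ lies in $G_xG_y$. It is therefore a word in $G_x$ followed by a word in $G_y$, so both cosets contain some $g_k$. Thus two vertices with adjacent images are adjacent in some copy $k$. Hence $\Gamma'$ is an induced subgraph of $\widetilde Y$. ∎

## 3. Rigid frames

**Proposition 4.** *Let $\Gamma_0$ be a finite graph and $\Pi=\{p_1,\dots,p_m\}$ a nonempty independent set in it, whose elements we call pins. There is a finite graph $\Gamma=\Gamma_0\sqcup R$, containing $\Gamma_0$ as an induced subgraph, with the following properties.*

1. *Each vertex of $R$ has at most one neighbour in $\Gamma_0$, and any such neighbour is a pin.*
2. *The graph $\Theta=R\cup\Pi$ is connected, and no cycle of length $3$ or $4$ in $\Gamma$ meets $R$.*
3. *For every embedding $\psi:A(\Theta)\to A(\Gamma)$ there are $h\in A(\Gamma)$ and nonzero integers $k_p$ such that $\psi(p)=hp^{k_p}h^{-1}$ for all $p\in\Pi$.*

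*Proof.* Put $k=2^{|\Gamma_0|}+m+2$. By Erdős [E], there are finite graphs of girth at least $5(m+1)$ that are not $(k-1)$-colourable. Let $R$ be one with the fewest vertices. Then $R$ is connected, its degrees are at least $k-1$, and deleting any vertex makes it $(k-1)$-colourable.

A shortest cycle of $R$ is isometrically embedded, so it contains vertices $c_0,\dots,c_m$ at mutual distance at least $5$. For $1\le i\le m$ and $0\le j\le i$, choose a neighbour $n_{ij}$ of $c_j$, all these vertices being distinct. Join $p_i$ to the vertices of $N_i=\{n_{i0},\dots,n_{ii}\}$. This defines $\Gamma$.

The sets $N_i$ are disjoint, and distinct vertices of one $N_i$ are at distance at least $3$ in $R$. Since the pins are independent, (1) and (2) follow. Now let $\psi$ be an embedding, and write $\sigma(v)=\tau(\psi(v))$.

*Step 1: types of the vertices of $R$.* For $r\in R$, the centralizer of $\psi(r)$ is nonabelian. By (C2) and (2), $\sigma(r)$ is either a single vertex of $R$ or a subset of $\Gamma_0$. Adjacent vertices of $R$ have different centralizers in $A(\Theta)$, so by (C3) their images have different types.

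Form a graph $R^+$ by adding to $R$ the nonempty subsets of $\Gamma_0$ as new vertices. Join all the new vertices to each other, and join $\{p_i\}$ to $N_i$. By the preceding paragraph and (C1), $\sigma$ defines a graph homomorphism $R\to R^+$.

Each new vertex has degree at most $k-2$. Hence, for any $x\in R$, a $(k-1)$-colouring of $R\setminus\{x\}$ extends greedily to $R^+\setminus\{x\}$. Since $R$ is not $(k-1)$-colourable, $\sigma(R)$ must contain $x$. This holds for every $x\in R$, so $\sigma$ restricts to an automorphism of $R$.

*Step 2: types of the pins.* By (C1), $\sigma(p_i)\subseteq\bigcap_{x\in\sigma(N_i)}\operatorname{st}(x)$. The set $\sigma(N_i)$ contains two vertices at distance at least $3$ in $R$, so this intersection misses $R$. By (1), $\sigma(p_i)$ is a single pin $p_{i'}$, and $\sigma(N_i)\subseteq N_{i'}$.

Thus $\sigma$ permutes $\bigcup_iN_i$, so $i\mapsto i'$ is onto. Comparing sizes gives $i'\ge i$. Therefore $i'=i$ and $\sigma(N_i)=N_i$ for all $i$.

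It follows that $\sigma|_R$ extends, by the identity on $\Gamma_0$, to an automorphism of $\Gamma$. Composing $\psi$ with its inverse does not affect (3). We may therefore assume that $\psi(v)=\bar v^{\,k_v}$ for every $v\in\Theta$, where $\bar v$ is a conjugate of $v$ and $k_v\ne0$. By (C1), $\bar u$ and $\bar v$ commute when $u$ and $v$ are adjacent.

*Step 3: a common conjugator.* The Cayley graph of $A(\Gamma)$ is the 1-skeleton of a CAT(0) cube complex. We use the following standard facts; see [W].

* Cosets of subgroups $\langle X\rangle$ span convex subcomplexes.
* Two disjoint convex subcomplexes are separated by a hyperplane.
* Finitely many pairwise intersecting convex subcomplexes have a common vertex.

Moreover, all edges $(g,gx)$ dual to one hyperplane have the same label $x$ and the same value of $gxg^{-1}$.

The set $P_v=\{g:gvg^{-1}=\bar v\}$ is a coset of $\langle\operatorname{st}(v)\rangle$. If $u,v\in\Theta$ are adjacent, then $P_u$ meets $P_v$. Indeed, for $g\in P_v$ the element $g^{-1}\bar ug$ lies in the retract $\langle\operatorname{st}(v)\rangle$. It therefore equals $g'ug'^{-1}$ for some $g'$ in that retract, and $gg'\in P_u\cap P_v$.

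To prove (3), it suffices to show that $P_{p_i}$ meets $P_{p_l}$ for $i\ne l$. Suppose instead that a hyperplane $H$ with label $x$ separates them. For $j=0,1$, consider the path
$$p_i,\ n_{ij},\ c_j,\ n_{lj},\ p_l .$$
Consecutive cosets along it meet. So it has an interior vertex $v_j$ such that $P_{v_j}$ meets both sides of $H$, and hence contains an edge dual to $H$. In particular $x\in\operatorname{st}(v_0)\cap\operatorname{st}(v_1)$.

The vertices $v_0,v_1$ are at distance at least $3$ in $R$. So $x$ is $p_i$ or $p_l$, and $\operatorname{st}(v_0)\cap\operatorname{st}(v_1)=\{x\}$.

Let $\tilde x=gxg^{-1}$, where $(g,gx)$ is dual to $H$. Choosing this edge in $P_{v_j}$ shows that $\tilde x$ commutes with $\bar v_j$. So does $\bar x$. By (C1), $\tilde x\bar x^{-1}$ is conjugate to a power of $x$. Its exponent sum is zero, so $\tilde x=\bar x$. Then $g$ and $gx$ both lie in $P_x$. This is impossible, because $P_x$ lies on one side of $H$. ∎

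## 4. A family of membership problems

**Lemma 5.** *There are a free group $F$ with basis $f_1,\dots,f_\ell$, a basis element $b$, finite sets $\mathcal X,\mathcal Y\subseteq F\setminus\{1\}$, and a computable sequence of nonempty reduced words $w_n\in F$ with the following property. For $\nu\ge1$, let $H_\nu$ be the subgroup generated by $\mathcal Y$, by $b^\nu$, and by all conjugates of elements of $\mathcal X$. Then*
$$w_n\in H_\nu\iff \nu\text{ divides }k!\text{ for some }k\in W_n .$$

*Proof.* In the free group $E$ on $b,c,h$, put
$$w_n=c^nhc^{-n},\qquad S=\langle b^{k!}w_mb^{-k!}: m\in\mathbb N,\ k\in W_m\rangle,\qquad S_\nu=\langle S,b^\nu\rangle .$$
If $\nu\mid k!$ for some $k\in W_n$, then $w_n\in S_\nu$.

For the converse, map $E$ to $\mathbb Z\wr(\mathbb Z/\nu\times\mathbb Z)$. Send $b,c$ to the standard generators of the acting group, and $h$ to the basis element of the base group at $(0,0)$. The image of $S_\nu$ is generated by the basis elements at the points $(k!\bmod\nu,\,m)$ with $k\in W_m$. The image of $w_n$ is the basis element at $(0,n)$. So $w_n\in S_\nu$ implies the divisibility condition.

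The double $E*_SE'$ is finitely generated and recursively presented. By Higman's theorem [H], it embeds in a finitely presented group $F/\langle\!\langle\mathcal X\rangle\!\rangle$. We may assume that the basis of $F$ includes the generators $b,c,h,b',c',h'$ of the double. Put $\mathcal Y=\{b',c',h'\}$. Then $H_\nu$ is the full preimage of $\langle S_\nu,E'\rangle$. Since $S\le S_\nu$, the normal form theorem for amalgams gives $\langle S_\nu,E'\rangle\cap E=S_\nu$. ∎

Thus if $W_n$ is infinite, $w_n$ lies in every $H_\nu$. If $W_n$ is finite, $w_n\notin H_\nu$ for some $\nu\ge2$.

## 5. A machine with unknown coefficients

### 5.1 Control graphs

There are five *data registers* $0,1,2,3,4$ and five *gates*. Each gate has an ordered pair of *indices*:
$$\alpha_1:(1,2),\qquad\beta_1:(2,1),\qquad\alpha_2:(3,4),\qquad\beta_2:(4,3),\qquad\delta:(3,4).$$
For a reduced word $g\in F$ and $i=1,2$, let $[g]_i$ be the word obtained by substituting $\beta_i^k\alpha_i\beta_i^{-k}$ for each $f_k$, without cancelling. Put
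$$U=\delta^{-1}\alpha_2\delta\alpha_2^{-1},\qquad V=\delta^{-1}U\delta .$$
Each gate $\gamma$ has two associated symbols $\gamma^-$ and $\gamma^+$, called *data moves*.

A *control graph* is a simple graph whose vertices are called *states*. A state may *enable* one data move, and an edge may *test* one data register. States and edges carry no such labels unless we specify them.

The *path for a gate* $\gamma$ with indices $(i,j)$ has four consecutive states $q,u,v,q'$. The state $u$ enables $\gamma^-$, and $v$ enables $\gamma^+$. Its three edges test $0,i,0$, in that order. The path for $\gamma^{-1}$ is the reverse path. The path for a word is the concatenation of the paths for its letters, taken from right to left.

Define a control graph $\mathcal M$ as follows. Begin with states $o,o_1,o_2,o_3$, edges $oo_1$ and $oo_2$ testing register $4$, and an edge $oo_3$ testing register $2$. Attach the following closed paths, disjoint except at their base points:

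* at $o$, the paths for $[g]_1$ with $g\in\mathcal Y$;
* at $o_1$, the paths for $[g]_1$ with $g\in\mathcal X$, and for $[f_k]_1[f_k]_2$ with $1\le k\le\ell$;
* at $o_2$, the paths for $[b]_1U$ and for $V$;
* at $o_3$, two unlabelled cycles of length four, whose eight edges are called *silent*.

Let $\mathcal Q_n$ be $\mathcal M$ with a *tail* attached. The tail starts at a new leaf $*$, consists of one unlabelled edge followed by the path for $[w_n]_1$, and ends at $o$.

Let $\mathcal Q$ be $\mathcal M$ with a leaf $*$ joined to $o$, and with a new closed path at $o$ for each $[f_k]_1$. This graph is triangle-free and independent of $n$. In both graphs, the edge at $*$ is the *root edge*.

Wrapping the tail around the new closed paths gives a label-preserving graph map $\pi:\mathcal Q_n\to\mathcal Q$ that is the identity on $\mathcal M$. It is locally injective because $w_n$ is reduced.

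### 5.2 Runs

The *registers* of $\mathcal Q_n$ or $\mathcal Q$ are its states together with the five data registers. Its *moves* are its edges, the ten data moves, and a symbol $\iota$. Each move $a$ has two sets of registers $D_a\subseteq T_a$, given in the table. Here $\gamma$ has indices $(i,j)$.

| Move $a$ | $D_a$ (registers changed) | $T_a$ (registers allowed to be nonzero) |
|---|---|---|
| $\iota$ | $\{*\}$ | $\{*\}$ |
| $\gamma^-$ | $\{0,i\}$ | all data registers, and the states enabling $\gamma^-$ |
| $\gamma^+$ | $\{0,i,j\}$ | all data registers, and the states enabling $\gamma^+$ |
| root edge $\{*,q\}$ | $\{*,q,1,3\}$ | $*$, $q$, and all data registers |
| other edge $qq'$ | $\{q,q'\}$ | $q$, $q'$, and the data registers it does not test |

Let $B_n$ and $B$ be the sets of moves of $\mathcal Q_n$ and $\mathcal Q$. We extend $\pi$ to a map $B_n\to B$ that fixes $\iota$ and the data moves.

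A *configuration* is a rational vector $x$ indexed by the registers. We write $x(r)$ for its coordinates and $\mathbf e_r$ for the basis vectors. A *weighting* assigns to each move $a$ an integer vector $d_a$ with support exactly $D_a$.

A *run* is a sequence $(a_1,c_1),\dots,(a_m,c_m)$ of moves and nonzero rationals whose configurations
$$x_0=0,\qquad x_i=x_{i-1}+c_id_{a_i}$$
satisfy $\operatorname{supp}x_{i-1}\subseteq T_{a_i}$ for all $i$. Then also $\operatorname{supp}x_i\subseteq T_{a_i}$. Multiplying all the $c_i$ by one nonzero rational gives another run.

A run is *closed* if $x_m=0$, and *reduced* if $a_i\ne a_{i+1}$ for all $i$. It is *tame* if each $x_i$ has at most one nonzero state coordinate. When there is one, we say that the *token* is at that state.

With the token at $q$, the only possible moves are the edges at $q$, the data move enabled by $q$, and $\iota$ if $q=*$. The token can be moved across an edge at $q$ whenever the tested register, if any, is zero.

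Fix a weighting and consider a token inside the path $q,u,v,q'$ for a gate $\gamma$ with indices $(i,j)$. Write $d^\pm=d_{\gamma^\pm}$. At $u$, the data vector moves on a line parallel to $d^-$. At $v$, it moves on a line parallel to $d^+$. Each such line meets each of the hyperplanes $x(0)=0$ and $x(i)=0$ exactly once. So the data on crossing one of the three edges determine the data on crossing the other two.

Consequently, leaving the path by the end where the token entered leaves the data unchanged. If register $0$ is zero, a complete crossing is possible in either direction. Crossing from $q$ to $q'$ applies to registers $1,\dots,4$ the linear map
$$\rho(\gamma):\quad\mathbf e_i\mapsto\lambda_\gamma\mathbf e_i+\mu_\gamma\mathbf e_j,\qquad\mathbf e_k\mapsto\mathbf e_k\quad(k\ne i),$$
where
$$(\lambda_\gamma,\mu_\gamma)=\frac{d^-(0)}{d^-(i)\,d^+(0)}\,\big(d^+(i),\,d^+(j)\big).$$
Crossing backwards applies the inverse. Both parameters are nonzero, and every pair of nonzero integers can be obtained by a choice of $d^\pm$.

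Extend $\rho$ multiplicatively to words. Crossing the path for a word $w$ applies $\rho(w)$. Entering that path and returning without crossing it has no effect on the data.

The gates $\alpha_1,\beta_1$ act only on registers $1,2$, and the others only on registers $3,4$. The commutator $\rho(U)$ is a shear. Conjugating it by $\rho(\delta)$ gives
$$\rho(U):\mathbf e_3\mapsto\mathbf e_3+\kappa\mathbf e_4,\qquad\rho(V):\mathbf e_3\mapsto\mathbf e_3+\lambda_\delta\kappa\mathbf e_4\tag{1}$$
for some $\kappa\in\mathbb Q$, with the other basis vectors fixed.

### 5.3 The two cases

**Lemma 6.** *Suppose $W_n$ is infinite. For every weighting of $\mathcal Q_n$ there is a tame run with integer coefficients that ends with a nonempty reduced sequence of silent moves, such that the configurations before and after this sequence are equal.*

*Proof.* Write $\lambda_\delta=\nu/\nu'$ with integers $\nu\ge1$ and $\nu'\neq0$. By (1), $\rho(U)^\nu=\rho(V)^{\nu'}$.

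Create a token with $\iota$ and move it across the root edge. The data vector $\xi$ is now supported on $\{1,3\}$. Cross the rest of the tail, reaching $o$ with data $\rho([w_n]_1)\xi$.

Whenever the token is at $o$ and registers $0$ and $4$ vanish, we can apply $\rho([g]_1)^{\pm1}$ and return to $o$, for each of the following elements $g$.

* For $g\in\mathcal Y$, use its closed path at $o$.
* For $g=frf^{-1}$ with $f\in F$ and $r\in\mathcal X$, go to $o_1$. Apply $\rho([f]_1[f]_2)^{-1}$, then $\rho([r]_1)$, then $\rho([f]_1[f]_2)$. Registers $3,4$ are restored, so the token can return.
* For $g=b^\nu$, go to $o_2$. Apply $\rho([b]_1U)^\nu$ and then $\rho(V)^{-\nu'}$. Again registers $3,4$ are restored.

The inverses are obtained by reversing these walks. These elements generate $H_\nu$, which contains $w_n$ by Lemma 5. So we can restore the data to $\xi$. Register $2$ then vanishes, and the token can pass to $o_3$.

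Going around a silent cycle multiplies the token's coordinate by a nonzero constant and does not change the data. Going around the commutator of the two silent cycles therefore restores the configuration. This is a reduced sequence of sixteen silent moves. Finally, multiply all coefficients by a common denominator. ∎

**Lemma 7.** *Suppose $W_n$ is finite. There is a weighting of $\mathcal Q_n$ for which every reduced closed run has no silent move and satisfies $\pi(a_i)\ne\pi(a_{i+1})$ for all $i$.*

*Proof.* Choose $\nu\ge2$ with $w_n\notin H_\nu$. Put $d_\iota=\mathbf e_*$. Give the root edge $\{*,q\}$ the weight $\mathbf e_q-\mathbf e_*+\mathbf e_1+\mathbf e_3$. Give each other edge $qq'$ the weight $\mathbf e_{q'}-\mathbf e_q$, with either orientation. Weight the data moves so that $(\lambda_\delta,\mu_\delta)=(\nu,1)$, and $(\lambda_\gamma,\mu_\gamma)=(1,2)$ for the other gates. Then $\kappa=2\nu-2\ne0$ in (1), and $\rho(V)=\rho(U)^\nu$.

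On registers $1,2$, the gates $\alpha_1$ and $\beta_1$ act by
$$\begin{pmatrix}1&0\\2&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&2\\0&1\end{pmatrix}.$$
These matrices freely generate a free group [Sa]. Its elements have determinant one, even off-diagonal entries, and diagonal entries congruent to $1$ modulo $4$. So its upper triangular elements are the powers of $\rho(\beta_1)$. The elements $\beta_1^k\alpha_1\beta_1^{-k}$ freely generate a subgroup meeting $\langle\beta_1\rangle$ trivially. The same applies to registers $3,4$. Hence, for $g\in F$,
$$\big(\rho([g]_1)\mathbf e_1\big)(2)=0\iff g=1\iff\big(\rho([g]_2)\mathbf e_3\big)(4)=0.\tag{2}$$

Consider a reduced closed run. We first show that it is tame. Otherwise, let $x_i$ be the first configuration with two nonzero state coordinates. Then $a_i$ is an edge $qq'$, and these coordinates are $q$ and $q'$. As the run is closed, there is a next move, and $q,q'\in T_{a_{i+1}}$. Adjacent states never enable the same data move, so $a_{i+1}=a_i$. This contradicts reducedness.

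An edge move changes two state coordinates by opposite nonzero amounts. In a tame run it must therefore carry the token across that edge, preserving its coordinate. Only $\iota$ can create, remove or rescale the token, and it requires all data to vanish.

Consider the part of the run between two consecutive uses of $\iota$, and suppose it has a token. After scaling, it starts at $\mathbf e_*$. The token crosses the root edge, and the data become $\mathbf e_1+\mathbf e_3$. If the token returns to $*$, reducedness forces the next move to be $\iota$, and this part ends.

We claim that at visits to $o,o_1,o_2$ the data have the following forms, with $g,g'\in F$ and $k\in\mathbb Z$.

| State | Data | Condition |
|---|---|---|
| $o$ | $\rho([g]_1)\mathbf e_1+\mathbf e_3$ | $g\in H_\nu w_n$ |
| $o_1$ | $\rho([g]_1)\mathbf e_1+\rho([g']_2)\mathbf e_3$ | $g'^{-1}g\in H_\nu w_n$ |
| $o_2$ | $\rho([g]_1)\mathbf e_1+\rho(U)^k\mathbf e_3$ | $b^{-k}g\in H_\nu w_n$ |

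At the first visit to $o$, take $g=w_n$. Incomplete excursions into the tail or a closed path change nothing. Each complete closed path preserves the relevant condition:

* At $o$, it multiplies $g$ on the left by an element of $\mathcal Y^{\pm1}$.
* At $o_1$, it fixes $g'^{-1}g$ or multiplies it on the left by a conjugate of an element of $\mathcal X^{\pm1}$.
* At $o_2$, it fixes $b^{-k}g$ or multiplies it on the left by $b^{\pm\nu}$.

Passing from $o$ to $o_1$ or $o_2$ gives the required form with $g'=1$ or $k=0$. Passing back requires register $4$ to vanish. This forces $g'=1$ by (2), or $k=0$ because $\kappa\ne0$. Finally, passing from $o$ to $o_3$ would require $g=1$ by (2). That is impossible, since $w_n\notin H_\nu$.

This proves the claim by induction and shows that the token never reaches $o_3$. So no silent move occurs.

If $\pi(a_i)=\pi(a_{i+1})$, then $a_i$ and $a_{i+1}$ are distinct edges at the state holding the token in $x_i$. This contradicts the local injectivity of $\pi$. ∎

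## 6. From runs to homomorphisms

Define a graph $\Lambda_n$ with three kinds of vertices:

* a vertex $z_r$ for each register $r$ of $\mathcal Q_n$;
* a *marker* $\hat a$ for each $a\in B_n$;
* a *history letter* $y_a$ for each nonsilent $a\in B$.

Its edges are exactly the following. Distinct vertices $z_r,z_{r'}$ are adjacent if one of $r,r'$ is a data register or if $r,r'$ are adjacent states. The marker $\hat a$ is adjacent to $z_r$ if $r\in T_a$. Every history letter is adjacent to every $z_r$ and every marker. Define $\Lambda$ in the same way, using the registers and moves of $\mathcal Q$.

The markers of $\Lambda_n$ freely generate a free group $P$. The history letters freely generate a free group $Y$. For $a\in B_n$, put
$$K_a=\{\hat a,\ y_{\pi(a)}\}\cup\{z_r:r\in D_a\},$$
omitting the history letter if $a$ is silent. This is a clique with between two and six vertices. Define $K_a\subseteq\Lambda$ for $a\in B$ likewise.

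Let $F(B_n)$ be the free group on $B_n$. Call a homomorphism $\phi:F(B_n)\to A(\Lambda_n)$ *diagonal* if each $\phi(a)$ is a product of nonzero powers of all the vertices of $K_a$. Retraction onto $P$ shows that a diagonal homomorphism is injective. The exponents of the $z_r$ in the elements $\phi(a)$ form a weighting.

**Proposition 8.** *There is a diagonal homomorphism $\phi$ with $\phi^{-1}(P)=1$ if and only if $W_n$ is finite.*

*Proof.* For an integer vector $x$ supported on a clique, write $z^x=\prod_r z_r^{x(r)}$.

Suppose $W_n$ is infinite and $\phi$ is diagonal. Take the run given by Lemma 6 for the associated weighting. At step $i$, the element $z^{x_{i-1}}$ commutes with $\hat a_i$, because $\operatorname{supp}x_{i-1}\subseteq T_{a_i}$. By tameness, the registers in $\operatorname{supp}x_{i-1}\cup D_{a_i}$ form a clique. Induction gives
$$\phi(a_1^{c_1}\cdots a_i^{c_i})=g_i\,\eta_i\,z^{x_i},\qquad g_i\in P,\quad\eta_i\in Y,$$
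where $\eta_i=\eta_{i-1}$ whenever $a_i$ is silent.

Write the word of the run as $uv$, where $v$ is the final silent sequence and $u$ consists of the first $j$ steps. Then $x_m=x_j$ and $\eta_m=\eta_j$. Hence
$$\phi(uvu^{-1})=g_mg_j^{-1}\in P .$$
Since $v$ is nonempty and reduced, $uvu^{-1}\ne1$.

Now suppose $W_n$ is finite. Take the weighting of Lemma 7 and put $\phi(a)=\hat a\,y_{\pi(a)}z^{d_a}$, omitting the history letter for silent $a$. Suppose $\phi(w)\in P$, where $w=a_1^{c_1}\cdots a_m^{c_m}$ with $m\ge1$, all $c_i\neq0$, and $a_i\neq a_{i+1}$. Put $x_i=\sum_{j\le i}c_jd_{a_j}$.

Fix a register $r$, and retract $A(\Lambda_n)$ onto
$$\langle P,z_r\rangle=(P'\times\langle z_r\rangle)*P'' .$$
Here $P'$ is generated by the markers $\hat a$ with $r\in T_a$, and $P''$ by the other markers. Split $w$ into maximal blocks according to whether $r\in T_{a_i}$. The blocks map to nontrivial elements of alternating free factors, so they give the normal form of the image of $\phi(w)$.

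That image lies in $P=P'*P''$, so every block has total $z_r$-exponent zero. Moves with $r\notin T_a$ do not change coordinate $r$. It follows that $x_m(r)=0$, and that $x_{i-1}(r)=0$ whenever $r\notin T_{a_i}$.

This holds for every $r$, so $w$ describes a reduced closed run. By Lemma 7, the retraction onto $Y$ sends $\phi(w)$ to the nonempty reduced word $y_{\pi(a_1)}^{c_1}\cdots y_{\pi(a_m)}^{c_m}$. But this retraction kills $P$, a contradiction. ∎

## 7. Proof of Theorem A

### 7.1 The target

Call a vertex of $\Lambda$ or $\Lambda_n$ *global* if it is one of $z_0,\dots,z_4$, the marker of a data move, or a history letter. Form $\Gamma_0$ by adding the following vertices to $\Lambda$.

* For each state $q$ of $\mathcal Q$, add a *hinge* $s_q$, joined to $z_q$ and to all global vertices.
* Add a pin $t$, joined to all markers and all hinges.
* Let $L$ be a nonempty subset of some $K_a$ with $a\in B$, or a set consisting of one hinge. For each such $L$, add two pins $p_L,p'_L$, each joined to the vertices of $L$.

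The hinges form an independent set $\Sigma$, and the pins form an independent set $\Pi$. Let $\Gamma=\Gamma_0\sqcup R$ and $\Theta=R\cup\Pi$ be given by Proposition 4. These graphs do not depend on $n$.

A clique meeting $R$ has at most two vertices, and a clique containing a pin has at most seven. Any other clique has at most five data vertices, one marker, one history letter, and two vertices among the states and hinges. So $\dim A(\Gamma)\le9$.

By Proposition 4(1), $\operatorname{st}(p_L)\cap\operatorname{st}(p'_L)=L$. Thus (C1) gives
$$C(p_L^{\,k})\cap C\big((p'_L)^{k'}\big)=\langle L\rangle\qquad(k,k'\ne0).\tag{3}$$

### 7.2 The sources

List the tail of $\mathcal Q_n$ as $o=v_0,v_1,\dots,v_m=*$. Let $\Gamma_n$ be the chain from Lemma 3 for the hinges $s_{\pi(v_0)},\dots,s_{\pi(v_{m-1})}$. Then $A(\Gamma_n)$ embeds in $A(\Gamma)$. The global vertices and $t$ belong to every copy in the chain.

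Give the edge $v_{i-1}v_i$ *level* $i$, give $\iota$ level $m$, and give all other moves in $B_n$ level $0$. Place $\Lambda_n$ in $\Gamma_n$ as follows.

* For a move $a$ of level $i$, send $\hat a$ to the marker of $\pi(a)$ in copy $i$.
* Send $z_{v_i}$ to $z_{\pi(v_i)}^{(i)}$.
* Send every other vertex to the vertex of the same name in copy $0$.

Consecutive hinges are distinct. So $z_{v_i}$ belongs exactly to copies $i$ and $i+1$, or only to copy $m$ if $i=m$. Each other nonglobal vertex of $\Lambda_n$ belongs to exactly one copy.

The nonglobal vertices placed in copy $0$ are therefore the states and edge markers of $\mathcal M$. Those in copy $i\ge1$ are $z_{v_{i-1}}$, $z_{v_i}$, the marker of the edge between them, and $\hat\iota$ if $i=m$. Every edge of $\Gamma_n$ lies in a copy, and $\pi$ preserves labels. It follows that $\Lambda_n$ is an induced subgraph of $\Gamma_n$. Moreover,
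$$K_a=K_{\pi(a)}^{(i)}\qquad\text{for a move $a$ of level }i.\tag{4}$$

Let $\Theta_n\subseteq\Gamma_n$ be the union of the copies of $\Theta$. For $\theta\in\Theta_n$, put $L_\theta=\operatorname{lk}_{\Gamma_n}(\theta)\cap\Lambda_n$. Define
$$\Delta_n=B_n\sqcup\Theta_n,$$
where $B_n$ is independent, $\Theta_n$ keeps its edges, and $a\in B_n$ is adjacent to $\theta$ exactly when $K_a\subseteq L_\theta$.

The graph $\Delta_n$ is computable from $n$. Each copy of $\Theta$ is an induced subgraph of it, and all these copies contain $t$. By (4), every move is adjacent to a pin, so $\Delta_n$ is connected.

The graph $\Theta_n$ maps homomorphically to $\Theta$, so it is triangle-free. The neighbours of a move are pins, which are pairwise nonadjacent. Hence $\Delta_n$ is triangle-free. Finally, no move is adjacent to $t$, since $L_t$ consists of markers only.

### 7.3 If $W_n$ is finite, there is an embedding

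By Proposition 8, choose a diagonal $\phi$ with $\phi^{-1}(P)=1$. We apply Lemma 2 to $B_n\sqcup\Theta_n$ and the induced subgraph $\Lambda_n\sqcup\Theta_n$ of $\Gamma_n$.

Every edge of $\Theta_n$ has an endpoint in a copy of $R$, and that endpoint has no neighbour in $\Lambda_n$. It remains to check that
$$\phi^{-1}(\langle L_\theta\rangle)=\langle a\in B_n:K_a\subseteq L_\theta\rangle\qquad(\theta\in\Theta_n).$$

For $\theta=t$, this says $\phi^{-1}(P)=1$. For any other $\theta$, the set $L_\theta$ contains at most one marker. If it contains none, retraction onto $P$ shows that both sides are trivial. If it contains $\hat a$, the same retraction shows that the left side lies in $\langle a\rangle$. For $k\ne0$, we have $\phi(a^k)\in\langle L_\theta\rangle$ exactly when $K_a\subseteq L_\theta$. This proves the equality.

Lemmas 2 and 3 now give
$$A(\Delta_n)\hookrightarrow A(\Lambda_n\sqcup\Theta_n)\le A(\Gamma_n)\hookrightarrow A(\Gamma).$$

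### 7.4 If there is an embedding, $W_n$ is finite

Let $\psi:A(\Delta_n)\to A(\Gamma)$ be any embedding. Apply Proposition 4 to each copy of $\Theta$. We obtain $h_0,\dots,h_m\in A(\Gamma)$ such that $\psi(p^{(i)})$ is a nonzero power of $h_iph_i^{-1}$ for every pin $p$.

Let $s$ be the hinge between copies $i$ and $i+1$. These copies share the pins $p_{\{s\}}$ and $p'_{\{s\}}$. For each of them, abelianization shows that the two expressions for its image have the same exponent. By (3), $h_i^{-1}h_{i+1}\in\langle s\rangle$. This element commutes with $\operatorname{lk}(s)$, so there is a well-defined homomorphism
$$J:A(\Gamma_n)\to A(\Gamma),\qquad x^{(i)}\mapsto h_ixh_i^{-1}.$$

Let $a\in B_n$ have level $i$, and put $K=K_{\pi(a)}$. By (4), $a$ commutes with $p_K^{(i)}$ and $(p'_K)^{(i)}$. By (3),
$$\psi(a)=h_i\Big(\prod_{x\in K}x^{k_x}\Big)h_i^{-1}$$
for some integers $k_x$.

No $k_x$ is zero. Otherwise $\psi(a)$ would commute with the image of $p_{K\setminus\{x\}}^{(i)}$. That pin is not adjacent to $a$ in $\Delta_n$, so this would contradict injectivity.

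Consequently $\psi|_{F(B_n)}=J\circ\phi$ for a diagonal homomorphism $\phi:F(B_n)\to A(\Lambda_n)$. Also $\psi(t)$ is a power of $J(t)$.

Suppose $\phi(w)\in P$. Since $t$ commutes with $P$ in $A(\Gamma_n)$, the elements $\psi(w)$ and $\psi(t)$ commute. So $w$ commutes with $t$ in $A(\Delta_n)$. But $B_n\cup\{t\}$ is independent in $\Delta_n$ and hence freely generates a free group. Therefore $w=1$.

Thus $\phi^{-1}(P)=1$, and $W_n$ is finite by Proposition 8. This completes the proof of Theorem A. ∎

## 8. Proof of Corollary B

(1) The word problem in right-angled Artin groups is uniformly decidable. An embedding exists exactly when there is a tuple of words satisfying the defining relations of the source, such that every source word with trivial image is itself trivial. This is a $\Sigma^0_2$ condition. The set $\{n:W_n\text{ is finite}\}$ is $\Sigma^0_2$-complete under many-one reductions [So, Chapter IV], so Theorem A gives completeness.

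(2) Such a function would leave a computable finite list of homomorphisms to consider for each $\Delta$. Injectivity of each is a $\Pi^0_1$ condition, so embeddability would be $\Pi^0_1$. This contradicts (1).

(3) The upper bound follows as in (1). Put $G=A(\Gamma)*\mathbb Z$, which always embeds in $G*A(\Delta_n)$. If $A(\Delta_n)$ embeds in $A(\Gamma)$, then $G*A(\Delta_n)$ embeds in $A(\Gamma)*A(\Gamma)*\mathbb Z$, which is an index-two subgroup of $G$.

Conversely, suppose $G*A(\Delta_n)$ embeds in $G$. Since $\Delta_n$ is connected and has an edge, $A(\Delta_n)$ is freely indecomposable and not cyclic. By the Kurosh subgroup theorem, it embeds in $A(\Gamma)$. Hence $G$ and $G*A(\Delta_n)$ embed in each other exactly when $W_n$ is finite. ∎

The embedding problem is thus decidable for targets of dimension at most two [KK, C1] and undecidable for targets of dimension at most nine. We have not determined the least dimension in which it becomes undecidable.
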